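\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\La}{\varLambda}
\newcommand{\el}{\mathbf e}
\newcommand{\patch}{\operatorname{patch}}
\newcommand{\EL}{\operatorname{EL}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[Local rules versus amenability]
{Linearly repetitive Delone sets: Local rules versus amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the topological full group of a non-periodic linearly repetitive
Delone set in dimension at least three. We show that this group is not
amenable whenever the set has perfect local rules or, more generally, admits
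no flips. In fact, it has a finitely generated subgroup with property (T)
relative to an infinite abelian subgroup. This applies in particular to
Danzer's icosahedral tiling.
\end{abstract}

\maketitle

\section{Introduction}

Linearly repetitive Delone sets were proposed by Lagarias/Pleasants \cite{LP}
as models of perfectly ordered quasicrystals. With respect to averaging they
behave much like crystals. They have uniform patch frequencies \cite{LP} and
satisfy a uniform subadditive ergodic theorem \cite{DL}.
Besbes/Boshernitzan/Lenz \cite{BBL} showed that this ergodic theorem, together
with a condition on return patterns, characterizes linear repetitivity among
non-periodic repetitive sets.

These averages are taken over translations. A non-periodic set has no
translation symmetries, but it has a large group of permutations in which the
displacement of each point can be read off from its neighborhood. This is its
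topological full group. Whether one can average over this group, i.e.\ whether
it is amenable, is a much more delicate matter.

On the line, the full group of every repetitive Delone set is amenable by the
theorem of Juschenko/Monod \cite{JM}. In dimension two, amenability was proved
for groups of interval exchanges of rank two in \cite{JMMS}, and recently for
certain groups of polygon exchanges in \cite{OAI}. The question was raised for
the Penrose tiling by Chornyi/Juschenko/Nekrashevych \cite{CJN}. On the other
hand, Elek/Monod \cite{EM} constructed a minimal $\Z^2$-subshift whose full
group contains a non-abelian free group (see \cite{Szo} as well). Their
configurations contain all reduced words of a free product, and so are far from
being linearly repetitive. We are led to ask:

\smallskip

Q1: Does perfect order, in the sense of linear repetitivity and local rules,
make the full group amenable?

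\smallskip

Q2: What happens for the familiar quasicrystals in three-space?

\smallskip

The answer to Question 1 in dimension three and higher is that perfect order
rules amenability out. Theorem \ref{thm:T} produces an infinite subgroup with
relative property (T) for every non-periodic linearly repetitive set without
flips. This also excludes the Haagerup property. The word `relative' cannot be
omitted, since by Juschenko/de la Salle \cite{JS} these groups have no infinite
subgroup with property (T). Theorem \ref{thm:NF} shows that sets with perfect
local rules have no flips, and it treats products and self-similar sets as
well. In particular, Question 2 is settled for Danzer's icosahedral tiling.

The proof is a renormalization. When the length scale is multiplied by $\rho$,
the group contains about $\rho^N$ commuting copies of its analogue at the new
scale. If the old generators move a vector by $\varepsilon$, then a new
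generator, applied in any number of copies at once, moves it by
$o(\rho^{N/2})\,\varepsilon$. After a small change of the vector, some copy
receives only the fraction $\rho^{-N/2}$ of this. Thus the error contracts.

Several ingredients have a history. Lemma \ref{lem:EL} is an instance of the
method of Dymara/Januszkiewicz \cite{DJ} and Ershov/Jaikin-Zapirain \cite{EJ}.
Lemma \ref{lem:share} borrows the idea of the detectability lemma \cite{AALV}.
Lemma \ref{lem:zeta} is a version, uniform in the scale, of the rational
deformation of Sadun/Williams \cite{SW}. Generation by local $3$-cycles is
familiar from \cite{Mat,CJN}, and translations of several `tracks' with total
shift zero are used in \cite{OAI}. We prove what we need of these.

\section{Notation and results}

Let $|\cdot|$ be the Euclidean norm on $\R^N$, let $B_R(p)$ be the closed ball
of radius $R$ around $p$, and put $B_R=B_R(0)$. Cardinality is denoted by
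$\sharp$. Two sets \emph{agree on} $B$ if they have the same intersection with
$B$.

A \emph{Delone set} is a uniformly discrete and relatively dense set
$\La\subset\R^N$. It is \emph{non-periodic} if $\La-t\neq\La$ for all $t\neq0$.
As in \cite{BBL}, a \emph{ball pattern} is a pair $P=(x,R)$ with $x\in\La$ and
$R>0$. Its \emph{patch} and its \emph{locater set} are
\[
\patch(x,R)=(\La-x)\cap B_R,\qquad
L_P=\{y\in\La:\patch(y,R)=\patch(x,R)\}.
\]
The set $\La$ is \emph{linearly repetitive} if there is $a\geq1$ such that, for
all ball patterns $P$ of radius $R\geq1$,
\begin{equation}\tag{LR}
\text{every point of $\R^N$ is within distance $aR$ of $L_P$.}
\end{equation}
A non-periodic set with (LR) has the \emph{repulsion property}: after enlarging
$a$, for the same $P$,
\begin{equation}\tag{RP}
\text{distinct points of $L_P$ have distance at least $R/a$}
\end{equation}
(see \cite[Lemma 2.4]{Sol} and \cite[Proposition 4.1]{BBL}).

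We say that $\La$ has \emph{no flips} if there is $A>1$ such that, for all
$t,p\in\R^N$ and $R\geq1$,
\begin{equation}\tag{NF}
\begin{gathered}
\text{if $\La$ and $\La-t$ agree on $B_{AR}(p)\setminus B_R(p)$,}\\
\text{then they agree on $B_R(p)$.}
\end{gathered}
\end{equation}

The \emph{topological full group} $G(\La)$ consists of all bijections
$g\colon\La\to\La$ for which there is $R>0$ such that $g(x)-x$ depends only on
$\patch(x,R)$ (compare \cite[Section 4]{CJN}).

Given a unitary representation of a group, a subset $S$ of the group and a
vector $\psi$, we write
\[
d(S,\psi)=\sup_{s\in S}\|s\psi-\psi\|.
\]

\begin{theorem}\label{thm:T}
Let $N\geq3$ and let $\La\subset\R^N$ be a non-periodic Delone set satisfying
{\em (LR)} and {\em (NF)}. Then there are a finite set $S\subset G(\La)$, a
subgroup $H\cong\bigoplus_{\N}\Z/3\Z$ of $\langle S\rangle$ and a constant $M$
such that
\[
d(H,\psi)\leq M\,d(S,\psi)
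\]
for every unitary representation of $\langle S\rangle$ and every vector $\psi$.
In particular, the pair $(\langle S\rangle,H)$ has relative property {\em (T)}.
\end{theorem}

\begin{coro}\label{cor:amen}
Under the assumptions of Theorem \ref{thm:T}, the group $G(\La)$ is not
amenable and does not have the Haagerup property.
\end{coro}

\begin{proof}
Either property provides a unitary representation which has almost invariant
unit vectors and whose coefficients vanish at infinity. (In the amenable case
take the regular representation.) Choose a unit vector with $d(S,\psi)\leq1/M$.
Then $\operatorname{Re}\langle h\psi,\psi\rangle\geq1/2$ for all $h$ in the
infinite set $H$, a contradiction.
\end{proof}

We next discuss when (NF) holds. Call a set \emph{$R$-admissible} if on each
ball of radius $R$ it agrees with some translate of $\La$. The \emph{hull} of
$\La$ consists of the sets which are $R$-admissible for all $R$. We say that
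$\La$ has \emph{perfect local rules} if, for some $R_0$, every $R_0$-admissible
set belongs to the hull. We call $\La$ \emph{self-similar} if $\La$ and
$\lambda\La$ are mutually locally derivable for some $\lambda>1$. This means
that there is $b_0>0$ with the following property: whenever one of the two sets
agrees on $B_{b_0}(p)$ with its translate by $t$, the other agrees at $p$ with
its translate by $t$.

\begin{theorem}\label{thm:NF}
A Delone set $\La$ with {\em (LR)} satisfies {\em (NF)} in each of the
following cases:
\begin{itemize}
\item[(i)] The set $\La$ has perfect local rules.
\item[(ii)] The set $\La$ is a product of two Delone sets of positive
dimension.
\item[(iii)] The set $\La$ is self-similar, and any two distinct elements of
its hull differ in infinitely many points.
\end{itemize}
\end{theorem}

Combining the two theorems we obtain:

\begin{coro}\label{cor:rules}
Let $N\geq3$. The full group of a non-periodic linearly repetitive Delone set
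in $\R^N$ with perfect local rules is not amenable and does not have the
Haagerup property.
\end{coro}

\begin{remark}
Danzer's icosahedral tiling of $\R^3$ is non-periodic, has finite local
complexity, comes from a primitive inflation and has perfect local rules
\cite{Dan}, \cite[Section 6.7]{BG}. It is linearly repetitive by
\cite[Lemma 2.3]{Sol}. So Corollary \ref{cor:rules} applies to every Delone set
mutually locally derivable with it. By case (ii), Theorem \ref{thm:T} also
applies to the product of three Fibonacci chains, and to the product of a
Penrose vertex set with a Fibonacci chain.
\end{remark}

Sections \ref{sec:ineq} and \ref{sec:code} prepare the proof of Theorem
\ref{thm:T}, which is given in Section \ref{sec:T}. Theorem \ref{thm:NF} is
proved in Section \ref{sec:NF}.

Throughout, $C$ and $c$ denote positive constants which may change from line to
line. They depend only on $N$ and $\La$, and never on the scales $R,r,\rho$ or
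on a representation.

\section{Three inequalities}\label{sec:ineq}

Delone sets play no role in this section. The first inequality is the place
where the dimension matters.

\begin{lemma}\label{lem:sob}
Let $N\geq3$, $\ell\in\N$, $Q=\{-2\ell,\dots,2\ell\}^N$ and $f\colon Q\to\R$.
Let $\mathcal E(f)$ be the sum of $(f(u)-f(u'))^2$ over all pairs of nearest
neighbors in $Q$. If $\kappa\geq1$ and $X,Y\subset Q$ satisfy
$\sharp Y\leq\kappa\,\sharp X$, then
\[
\sum_Yf^2\leq C\Big(\kappa\sum_Xf^2+\ell^2\kappa^{1-2/N}\mathcal E(f)\Big).
\]
\end{lemma}

\begin{proof}
We may assume $X\neq\emptyset$. Let $\bar f$ be the mean of $f$. The
Sobolev--Poincar\'e inequality on a discrete cube says that
$\|f-\bar f\|_{2N/(N-2)}^2\leq C\mathcal E(f)$ for the counting measure, with
$C$ independent of $\ell$. By H\"older's inequality,
$\sum_Z(f-\bar f)^2\leq C(\sharp Z)^{2/N}\mathcal E(f)$ for every $Z\subset Q$.
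Therefore
\[
\sum_Yf^2\leq2\,\sharp Y\,\bar f^2+C(\sharp Y)^{2/N}\mathcal E(f),\qquad
\sharp X\,\bar f^2\leq2\sum_Xf^2+C(\sharp X)^{2/N}\mathcal E(f).
\]
Insert the second estimate into the first, and use
$\sharp Y\,(\sharp X)^{2/N-1}\leq(\sharp Y)^{2/N}\kappa^{1-2/N}$ and
$(\sharp Y)^{2/N}\leq25\ell^2$.
\end{proof}

For a finite group $K$ acting unitarily, let $\Pi_K$ be the orthogonal
projection onto the fixed vectors. It is the average of the elements of $K$,
and so
\begin{equation}\label{eq:proj}
\|\psi-\Pi_K\psi\|\leq d(K,\psi)\leq2\|\psi-\Pi_K\psi\|.
\end{equation}
For a ring $\mathcal R$, let $\EL_3(\mathcal R)$ be the group generated by the
elementary matrices $\el_{pq}(f)$, where $p\neq q$ and $f\in\mathcal R$.

\begin{lemma}\label{lem:EL}
Let $\mathcal R$ be a finite commutative $\F_5$-algebra generated by a linear
subspace $V$ containing $1$. Then the groups $K_1=\el_{12}(\F_5)$,
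$K_2=\el_{23}(\F_5)$ and $K_3=\el_{31}(V)$ generate $\EL_3(\mathcal R)$, and in
every unitary representation
\[
d(\EL_3(\mathcal R),\psi)^2\leq40\sum_{i=1}^3d(K_i,\psi)^2.
\]
\end{lemma}

\begin{proof}
The relations $[\el_{pq}(f),\el_{qr}(f')]=\el_{pr}(ff')$ for distinct $p,q,r$
yield first all $\el_{pq}(\F_5)$, then all $\el_{pq}(V)$, and then all
$\el_{pq}(\mathcal R)$.

Put $\Pi_i=\Pi_{K_i}$ and $D_i=1-\Pi_i$. We claim that
\begin{equation}\label{eq:angle}
D_iD_j+D_jD_i\geq-5^{-1/2}(D_i+D_j)\qquad(i<j).
\end{equation}
The group $K_i$ is generated by one element $g$. The map
$x\mapsto[g,x]=gxg^{-1}x^{-1}$ is a homomorphism of $K_j$ onto a central
subgroup of $\langle K_i,K_j\rangle$. It suffices to prove \eqref{eq:angle} on
the subspace where this subgroup acts by a given character $\chi$.

If $\chi=1$, then $D_i$ and $D_j$ commute there and \eqref{eq:angle} is clear.
Otherwise, the identity
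\[
\Pi_ix\Pi_i=\Pi_igxg^{-1}\Pi_i=\chi([g,x])\,\Pi_ix\Pi_i
\]
shows that $\Pi_ix\Pi_i=0$ for all $x\in K_j$ outside a subgroup of index $5$.
Hence $\|\Pi_i\Pi_j\Pi_i\|\leq1/5$, and
$\|\Pi_i+\Pi_j\|\leq1+\|\Pi_i\Pi_j\|\leq1+5^{-1/2}$. Thus
$D_i+D_j\geq1-5^{-1/2}$. This gives
$(D_i+D_j)^2\geq(1-5^{-1/2})(D_i+D_j)$, which is \eqref{eq:angle}.

For $D=D_1+D_2+D_3$ we obtain $D^2\geq(1-2/\sqrt5)D\geq D/10$. The kernel of
$D$ is the space of vectors fixed by $\EL_3(\mathcal R)$. So the squared
distance of $\psi$ from this space is at most $10\sum_i\|D_i\psi\|^2$. Now use
\eqref{eq:proj}.
\end{proof}

\begin{lemma}\label{lem:share}
Let $U$ be a set of $m$ elements. Let $s_{l,u}$, for $1\leq l\leq n$ and
$u\in U$, be unitaries of finite order such that $s_{l,u}$ and $s_{l',u'}$
commute whenever $u\neq u'$. Suppose that
\[
d\big(\langle s_{l,u}:u\in U\rangle,\psi\big)\leq\delta
\qquad\text{for every }l.
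\]
Then there are a vector $\varphi$ and an element $u\in U$ with
\[
\|\varphi-\psi\|\leq2n^2\delta,\qquad
\max_l\|s_{l,u}\varphi-\varphi\|\leq3n^2\delta/\sqrt m.
\]
\end{lemma}

\begin{proof}
Let $\Pi_{l,u}$ be the projection onto the fixed vectors of $s_{l,u}$, and put
$\Pi_l=\prod_u\Pi_{l,u}$. Then $\|\psi-\Pi_l\psi\|\leq\delta$. Define
\[
T_u=\Pi_{n,u}\cdots\Pi_{1,u},\qquad T=\prod_uT_u=\Pi_n\cdots\Pi_1.
\]
Since $\|\Pi_{l-1}\cdots\Pi_1\psi-\psi\|\leq(l-1)\delta$, we have
\[
\|\psi\|^2-\|T\psi\|^2
=\sum_{l=1}^n\|(1-\Pi_l)\Pi_{l-1}\cdots\Pi_1\psi\|^2\leq n^3\delta^2.
\]
The operators $\Delta_u=1-T_u^*T_u$ commute and lie between $0$ and $1$. With
$\Delta=\sum_u\Delta_u$ we thus have
$T^*T=\prod_u(1-\Delta_u)\leq e^{-\Delta}$. Put
$\varphi=1_{[0,1]}(\Delta)\psi$. As $\min(x,1)\leq2(1-e^{-x})$ for $x\geq0$, it
follows that
\[
\|\psi-\varphi\|^2+\langle\Delta\varphi,\varphi\rangle
=\langle\min(\Delta,1)\psi,\psi\rangle\leq2n^3\delta^2.
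\]
This gives the first estimate, and it gives $u$ with
$\langle\Delta_u\varphi,\varphi\rangle\leq2n^3\delta^2/m$.

Put $\varphi_0=\varphi$ and $\varphi_l=\Pi_{l,u}\varphi_{l-1}$. Then
$\sum_l\|\varphi_l-\varphi_{l-1}\|^2=\langle\Delta_u\varphi,\varphi\rangle$, so
$\|\varphi_l-\varphi\|^2\leq2n^4\delta^2/m$. As $s_{l,u}$ fixes $\varphi_l$, the
second estimate follows.
\end{proof}

\section{Lattice codes of linearly repetitive Delone sets}\label{sec:code}

In this section and the next, $\La$ is as in Theorem \ref{thm:T}, and we assume
$0\in\La$. At each scale we encode $\La$ by a coloring of $\Z^N$, with
constants that do not depend on the scale.

Fix $R\geq1$ and put $L=L_{(0,R)}$. For $r\geq1$, every patch of radius $rR$
centered in $L$ occurs at a point of $L\cap B_{arR}$, by (LR). Hence (RP) gives
\begin{equation}\label{eq:count}
\sharp\{\patch(y,rR):y\in L\}\leq Cr^N.
\end{equation}
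For $p\in\R^N$ choose a nearest point $[p]\in L$, so that $|p-[p]|\leq aR$. A
\emph{chain} is a finite sequence in $L$ whose steps have length at most $3aR$.
Applying $[\,\cdot\,]$ to closely spaced points of a path produces a chain.

\begin{lemma}\label{lem:zeta}
There is a map $\zeta\colon L\to\Z^N$ with the following properties.
\begin{itemize}
\item[(a)] For $|y'-y|\leq3aR$, the vector $\zeta(y')-\zeta(y)$ depends only on
$y'-y$.
\item[(b)] $\frac1{2R}|y'-y|\leq|\zeta(y')-\zeta(y)|\leq\frac CR|y'-y|$ for all
$y,y'\in L$.
\item[(c)] Every point of $\Z^N$ is within distance $b$ of $\zeta(L)$, where
$b$ depends only on $\La$.
\end{itemize}
\end{lemma}

\begin{proof}
We measure lengths in units of $R$. Let $\mathcal V=(L-L)\cap B_{5a}$. By
\eqref{eq:count} and (RP) we have $\sharp\mathcal V\leq C$. Put
$\eta=1/(4+4a)$. Dirichlet's theorem on simultaneous approximation gives an
integer $1\leq q\leq C$ and points $z(x)\in\Z^N$ with $|qx-z(x)|\leq\eta$ for
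all $x\in\mathcal V$.

For $|p-p'|\leq3a$ put $\xi(p,p')=z([p']-[p])$. If $p,p',p''$ have mutual
distances at most $3a$, then
\[
\xi(p,p')+\xi(p',p'')=\xi(p,p''),
\]
because the two sides are integer vectors at distance at most $3\eta<1$. Define
$\zeta(p)$ by summing $\xi$ along a fine subdivision of the segment from $0$ to
$p$. Cutting the triangle $0,p,p'$ into small triangles shows that
$\zeta(p')-\zeta(p)=\xi(p,p')$ for $|p-p'|\leq3a$. This gives (a).

The segment between distinct $y,y'\in L$ can be cut into at most
$|y'-y|+1\leq(1+a)|y'-y|$ parts of length at most $1$. Therefore
\begin{equation}\label{eq:almostlinear}
|\zeta(y')-\zeta(y)-q(y'-y)|\leq\tfrac14|y'-y|,
\end{equation}
which gives (b). Given $w\in\Z^N$, choose $y\in L$ for which
$\sigma=|w-\zeta(y)|$ is minimal, and put $y'=[y+(w-\zeta(y))/q]$. By
\eqref{eq:almostlinear},
$\sigma\leq|w-\zeta(y')|\leq qa+(\sigma+a)/4$. This gives (c).
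\end{proof}

The \emph{code} of $\La$ at scale $R$ is the function $\omega$ on $\Z^N$ given
by
\[
\omega(\zeta(y))=\patch(y,4aR)\quad(y\in L),\qquad
\omega(v)=*\quad(v\notin\zeta(L)).
\]
It takes at most $C$ values, and we call its level sets \emph{letter sets}. The
\emph{$r$-pattern} at $v$ is the family $(\omega(v+u))_{|u|\leq r}$. A set
$W\subset\Z^N$ is \emph{$r$-local} if membership of $v$ in $W$ depends only on
the $r$-pattern at $v$. Unions of $r$-local sets are $r$-local, and the
translate by $u$ of an $r$-local set is $(r+|u|)$-local.

\begin{lemma}\label{lem:dict}
Let $y,y+t\in L$, let $k=\zeta(y+t)-\zeta(y)$, and let $r\geq1$.
\begin{itemize}
\item[(a)] Suppose that $\La$ and $\La-t$ agree on $B_{7arR}(y)$. Then
$y'+t\in L$ and $\zeta(y'+t)=\zeta(y')+k$ for all $y'\in L\cap B_{2rR}(y)$.
Moreover, the $r$-patterns at $\zeta(y)$ and $\zeta(y+t)$ coincide.
\item[(b)] Let $\Sigma\subset\R^N$ be path connected with $y\in[\Sigma]$. If
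$\omega(v+k)=\omega(v)$ for all $v\in\zeta([\Sigma])$, then $\La$ and $\La-t$
agree on $\Sigma$.
\item[(c)] For $P=(y,rR)$, the set $\zeta(L_P)$ is $Cr$-local.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Join $y$ to $y'$ by a chain in $B_{(2r+a)R}(y)$. Its translate by $t$ is a
chain as well, so Lemma \ref{lem:zeta}(a) gives $\zeta(y'+t)=\zeta(y')+k$. Also
$\patch(y',4aR)=\patch(y'+t,4aR)$. By Lemma \ref{lem:zeta}(b), every point of
$\zeta(L)$ within distance $r$ of $\zeta(y)$ is such a $\zeta(y')$. The same
holds with $y$ and $y+t$ exchanged, so the symbols $*$ match too.

(b) The equality $\omega(\zeta(y)+k)=\omega(\zeta(y))$ says that $\La$ and
$\La-t$ agree on $B_{4aR}(y)$. Hence every $y'\in L\cap B_{3aR}(y)$ satisfies
$y'+t\in L$ and $\zeta(y'+t)=\zeta(y')+k$. If $y'\in[\Sigma]$, it can therefore
take over the role of $y$. Any two points of $[\Sigma]$ are joined by a chain in
$[\Sigma]$, and the balls $B_{4aR}(y')$ with $y'\in[\Sigma]$ cover $\Sigma$.

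(c) Apply (b) to the balls of radius $rR$ around the points of $L_P$, and use
Lemma \ref{lem:zeta}(b).
\end{proof}

By Lemma \ref{lem:dict}(a), Lemma \ref{lem:zeta}(c) and \eqref{eq:count}, there
are at most $Cr^N$ different $r$-patterns. The next lemma is our only use of
(NF).

\begin{lemma}\label{lem:sparse}
There is $\gamma\in(0,1)$, depending only on $\La$, with the following
property. For every $r\in\N$ there is a non-empty set
$E\subset\Z^N\cap B_{2r}$ with $\sharp E\leq Cr^{N-\gamma}$ such that the family
$(\omega(v+u))_{u\in E}$ determines the $r$-pattern at $v$.
\end{lemma}

\begin{proof}
For $k\in\Z^N$ put $\mathcal D_k=\{v:\omega(v+k)\neq\omega(v)\}$. We first find
$A'>1$, depending only on $\La$, such that for all $w\in\mathcal D_k$ and all
real $r\geq1$
\begin{equation}\label{eq:perfect}
\mathcal D_k\cap\{v:r<|v-w|\leq A'r\}\neq\emptyset.
\end{equation}
Measure lengths in $\R^N$ in units of $R$, and choose $y_0\in L$ with
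$|\zeta(y_0)-w|\leq b$. Put $s=2(r+b)+2a$ and
\[
\Sigma=\{p:s\leq|p-y_0|\leq A_1s\},
\]
where $A_1\geq A$ is a constant to be chosen. The shell $\Sigma$ is path
connected. By Lemma \ref{lem:zeta}(b), the set $\zeta([\Sigma])$ lies in the
annulus of \eqref{eq:perfect} once $A'$ is large in terms of $A_1$.

Suppose that \eqref{eq:perfect} fails, and take $y\in[\Sigma]$ with
$|y-y_0|\leq s+a$. Then $\omega(\zeta(y)+k)=\omega(\zeta(y))\neq*$, so
$\zeta(y)+k=\zeta(y+t)$ for some $y+t\in L$. By Lemma \ref{lem:dict}(b), the
sets $\La$ and $\La-t$ agree on $\Sigma$. By (NF) they agree on
$B_{A_1s}(y_0)$. Now $|w-\zeta(y)|\leq Cs$ with $C$ independent of $A_1$. For
large $A_1$, Lemma \ref{lem:dict}(a) thus yields $\omega(w+k)=\omega(w)$. This
contradiction proves \eqref{eq:perfect}.

Apply \eqref{eq:perfect} with $2r$ in place of $r$. It shows that a ball of
radius $(2A'+1)r$ centered in $\mathcal D_k$ contains two disjoint balls of
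radius $r$ centered in $\mathcal D_k$. With $2\gamma=\log2/\log(2A'+1)$,
induction gives
\[
\sharp(\mathcal D_k\cap B_r(w))\geq\tfrac12r^{2\gamma}
\qquad(w\in\mathcal D_k,\ r\geq1).
\]
So two $2r$-patterns which differ somewhere in $B_r$ differ on a proportion at
least $cr^{2\gamma-N}$ of $\Z^N\cap B_{2r}$. There are at most $Cr^{2N}$ such
pairs. Draw $\lceil C'r^{N-\gamma}\rceil$ points of $\Z^N\cap B_{2r}$ uniformly
and independently. The probability that they fail to distinguish one of these
pairs is at most $Cr^{2N}\exp(-cC'r^\gamma)$. For a large constant $C'$ this is
less than $1$ for all $r\geq1$.
\end{proof}

It remains to compare two scales. Write each $v\in\Z^N$ as
\[
v=\zeta(y(v))+o(v),\qquad y(v)\in L,
\]
with $o(v)$ as short as possible, ties being broken lexicographically. Then
$|o(v)|\leq b$, and $o(v)$ depends only on the $b$-pattern at $v$. From now on
$e$ denotes a vector of $\Z^N$ with $|e|\leq1$. By Lemma \ref{lem:zeta}(b),
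\begin{equation}\label{eq:step}
|y(v+e)-y(v)|\leq(4b+2)R.
\end{equation}
Put $C_0=7a(4b+2)$. We divide $\Z^N$ into \emph{classes} according to the pair
$\big(o(v),\patch(y(v),C_0R)\big)$. Estimate \eqref{eq:count} and Lemma
\ref{lem:dict}(a) with $r=4b+2$ give the following facts.

\smallskip
\noindent{\bf Fact 1.} There are at most $C$ classes.

\noindent{\bf Fact 2.} For each $e$, the quantities $\omega(v+e)$, $o(v+e)$ and
$y(v+e)-y(v)$ are constant on each class.

\noindent{\bf Fact 3.} The map $v\mapsto y(v)$ sends each class onto the locater
set of a ball pattern of radius $C_0R$.

\begin{lemma}\label{lem:j}
For every $\rho\geq C$ there are a map $j\colon\Z^N\to\Z^N$ and a cube
$U=\{0,\dots,h-1\}^N$, with $\max(2,c\rho)\leq h\leq\rho$, such that:
\begin{itemize}
\item[(a)] The map $(v,u)\mapsto j(v)+u$ is injective on $\Z^N\times U$.
\item[(b)] On each class $Z$ of scale $\rho R$, the vector $j(v+e)-j(v)$ has a
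constant value $k(Z,e)$, and $|k(Z,e)|\leq C\rho$.
\item[(c)] For each such class, $j(Z)$ is $C\rho$-local for the code at scale
$R$.
\end{itemize}
\end{lemma}

\begin{proof}
Mark objects of scale $\rho R$ by a tilde. Then $\tilde L\subset L$, and
distinct points of $\zeta(\tilde L)$ have distance at least $\rho/(2a)$. Let
$h$ be the largest integer with $h(2b+\sqrt N)<\rho/(2a)$, and put
\[
j(v)=\zeta(\tilde y(v))+h\,\tilde o(v).
\]
The point $j(v)+u$ determines first $\tilde y(v)$, and then $\tilde o(v)$ and
$u$. This proves (a). Part (b) follows from Fact 2 and \eqref{eq:step} at scale
$\rho R$, together with Lemma \ref{lem:zeta}(b) and Lemma \ref{lem:dict}(a) at
scale $R$, the latter with $r=(4b+2)\rho$. By Fact 3, the set $j(Z)$ is a
translate, by a vector of length at most $hb$, of a set $\zeta(L_P)$ with $P$
of radius $C_0\rho R$. So (c) follows from Lemma \ref{lem:dict}(c).
\end{proof}

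\section{Relative property (T)}\label{sec:T}

Here we prove Theorem \ref{thm:T}. Put $I=\F_5^3$ and $\Omega=\Z^N\times I$. We
call $\Z^N\times\{i\}$ the \emph{track} $i$. For $W\subset\Z^N$, $k\in\Z^N$ and
a triple $\tau=(i_1,i_2,i_3)$ of distinct elements of $I$, let
$\sigma_\tau(W,k)$ be the permutation of $\Omega$ which acts by
\[
(v,i_1)\mapsto(v+k,i_2)\mapsto(v,i_3)\mapsto(v,i_1)\qquad(v\in W)
\]
and fixes all other points. Let $S_R$ be the set of all $\sigma_\tau(W,e)$,
where $W$ is a letter set at scale $R$ and $|e|\leq1$. Put
$\Gamma_R=\langle S_R\rangle$. Note that $\sharp S_R\leq C$.

\begin{lemma}\label{lem:embed}
For large $R$, the group $\Gamma_R$ embeds in $G(\La)$.
\end{lemma}

\begin{proof}
For large $R$ we can choose distinct points $p(o,i)\in\La\cap B_{R/(3a)}$,
indexed by $o\in\Z^N\cap B_b$ and $i\in I$. Then
$\Phi(v,i)=y(v)+p(o(v),i)$ lies in $\La$, and $\Phi$ is injective by (RP).
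Transport $\Gamma_R$ by $\Phi$ and extend by the identity. By Facts 1--3, each
generator becomes a translation on each of the finitely many sets
$\Phi(Z\times\{i\})$, where $Z$ is a class, and these sets have the form
$L_P+p$. Membership in such a set is determined by a patch of fixed radius. So
the generators belong to $G(\La)$.
\end{proof}

The function $g\mapsto\|g\psi-\psi\|$ is subadditive and invariant under
inversion. Hence it is at most $d(S_R,\psi)$ times the word length of $g$. We
need three observations on words in $S_R$.

\smallskip
\noindent{\bf Fact 4.} Let $W$ be a letter set or $\Z^N$. The map which applies
a given even permutation of $I$ over each point of $W$ has word length at most
$C$.

Indeed, even permutations are products of $3$-cycles, and $\sigma_\tau(\Z^N,e)$
is the product of the $\sigma_\tau(W,e)$ over all letter sets $W$.

\smallskip
\noindent{\bf Fact 5.} If $k_i\in\Z^N$ and $\sum_{i\in I}k_i=0$, then
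$(v,i)\mapsto(v+k_i,i)$ has word length at most $C\max_i|k_i|$.

Indeed, $\sigma_\tau(\Z^N,e)\,\sigma_\tau(\Z^N,0)^{-1}$ translates track $i_2$
by $e$ and track $i_3$ by $-e$, and fixes the other tracks.

\smallskip
\noindent{\bf Fact 6.} The permutation $\sigma_\tau(W,k)$ is the conjugate of
$\sigma_\tau(W,0)$ by the map which translates track $i_2$ by $k$ and a fourth
track by $-k$.

\smallskip
Put $\beta=\gamma(\frac12-\frac1N)$. It is positive because $N\geq3$.

\begin{prop}\label{prop:cost}
Let $r\in\N$, let $W$ be $r$-local at scale $R$, and let $|k|\leq r$. Then
$\sigma_\tau(W,k)\in\Gamma_R$, and in every unitary representation of
$\Gamma_R$
\[
\|\sigma_\tau(W,k)\psi-\psi\|\leq Cr^{N/2-\beta}\,d(S_R,\psi).
\]
\end{prop}

\begin{proof}
Put $\varepsilon=d(S_R,\psi)$. Since $N/2-\beta\geq1$, Facts 5 and 6 allow us
to assume $k=0$.

Take $E$ from Lemma \ref{lem:sparse} and put $\kappa=\sharp E$. For
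$u\in\Z^N$, let $V_u$ be the space of functions $\Z^N\to\F_5$ whose value at
$v$ depends only on $\omega(v+u)$. Let $V=\sum_{u\in E}V_u$, and let
$\mathcal R$ be the finite algebra generated by $V$. It consists of all
functions of $(\omega(v+u))_{u\in E}$, so it contains $1_W$. A matrix
$g\in\EL_3(\mathcal R)$ acts on $\Omega$ by $(v,i)\mapsto(v,g(v)i)$. The groups
$F_u=\el_{31}(V_u)$, $u\in\Z^N$, act in the same way, and they commute with one
another.

Let $\theta_u\in\Gamma_R$ translate every track $i\neq0$ by $u$, and track $0$
by $-124u$. Since matrices fix $0\in I$, we have
\begin{equation}\label{eq:cov}
\theta_u^{-1}F_w\theta_u=F_{w+u}.
\end{equation}
An elementary matrix over $\F_5$ has odd order, so it permutes $I$ evenly. By
Fact 4, the elements of $F_0$, $K_1=\el_{12}(\F_5)$ and $K_2=\el_{23}(\F_5)$
have word length at most $C$. By \eqref{eq:cov} and Lemma \ref{lem:EL}, all
$F_u$ and $\EL_3(\mathcal R)$ lie in $\Gamma_R$.

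The main step is to estimate the distance from $\psi$ to the fixed vectors of
$K_3=\el_{31}(V)$. With $\Pi_u=\Pi_{F_u}$, this distance is
\[
\alpha=\Big\|\Big(1-\prod_{w\in E}\Pi_w\Big)\psi\Big\|.
\]
Put $\psi_u=\theta_u^{-1}\psi$. By \eqref{eq:cov} and Fact 5, for every $u$,
\begin{equation}\label{eq:three}
\begin{gathered}
\Big\|\Big(1-\prod_{w\in E}\Pi_{w+u}\Big)\psi_u\Big\|=\alpha,\\
\|(1-\Pi_u)\psi_u\|\leq C\varepsilon,\qquad
\|\psi_{u+e}-\psi_u\|\leq C\varepsilon.
\end{gathered}
\end{equation}
Let $\ell=2r$, let $Q$ be as in Lemma \ref{lem:sob}, and put
$Q_0=\{-\ell,\dots,\ell\}^N$. Then $Q_0+E\subset Q$. For $X\subset Q$ define
\[
\Pi^X=\prod_{u\in X}(1-\Pi_u)\prod_{u\in Q\setminus X}\Pi_u,\qquad
f_X(u)=\|\Pi^X\psi_u\|,\qquad Y_X=Q_0\cap(X-E).
\]
The $\Pi^X$ are mutually orthogonal projections with sum $1$. Hence the three
statements in \eqref{eq:three} give, in this order,
\[
\begin{gathered}
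\sum_X\sum_{u\in Y_X}f_X(u)^2=\alpha^2\,\sharp Q_0,\\
\sum_X\sum_{u\in X}f_X(u)^2\leq C\varepsilon^2\,\sharp Q,\qquad
\sum_X\mathcal E(f_X)\leq C\varepsilon^2\,\sharp Q.
\end{gathered}
\]
We have $\sharp Y_X\leq\kappa\,\sharp X$. Apply Lemma \ref{lem:sob} to each
$f_X$ and sum over $X$. As $\kappa\leq Cr^{N-\gamma}$, we obtain
\[
\alpha^2\leq C\big(\kappa+r^2\kappa^{1-2/N}\big)\varepsilon^2
\leq Cr^{N-2\beta}\varepsilon^2.
\]
Lemma \ref{lem:EL} now gives
$\|\el_{12}(1_W)\psi-\psi\|\leq Cr^{N/2-\beta}\varepsilon$.

The alternating group of $I$ is simple. So in this group every $3$-cycle is a
product of at most $C$ conjugates of $\el_{12}(1)$. Accordingly,
$\sigma_\tau(W,0)$ is a product of at most $C$ conjugates of $\el_{12}(1_W)$ by
even permutations of the tracks. Fact 4 finishes the proof.
\end{proof}

An injection $\Omega\to\Omega$ induces an injective endomorphism of the
permutation group of $\Omega$, by transport and extension by the identity.

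\begin{prop}\label{prop:ren}
There are constants $\rho>1$ and $C_*$ such that the following holds for every
$R\geq1$. There are an embedding $\iota\colon\Gamma_{\rho R}\to\Gamma_R$,
induced by an injection $\Omega\to\Omega$, and an element $g\in\Gamma_R$ of
order three, supported off the image of this injection, with the following
property. For every unitary representation of $\Gamma_R$ and every $\psi$ there
is $\psi'$ with
\[
\|\psi'-\psi\|+\|g\psi-\psi\|\leq C_*\,d(S_R,\psi),\qquad
d(\iota(S_{\rho R}),\psi')\leq\tfrac12\,d(S_R,\psi).
\]
\end{prop}

\begin{proof}
Let $\rho$ be large, and take $j$ and $U$ from Lemma \ref{lem:j}. The set
$J=j(\Z^N)$ is $C\rho$-local. For $u\in U$ let $\iota_u$ be induced by
$(v,i)\mapsto(j(v)+u,i)$. These injections have disjoint images. Put
$\iota=\iota_0$, and put $g=\sigma_\tau(J+u_0,0)$ for some fixed $\tau$ and
$u_0\in U\setminus\{0\}$. Write
\[
\delta=\rho^{N/2-\beta}\,d(S_R,\psi).
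\]
By Proposition \ref{prop:cost}, $g\in\Gamma_R$ and $\|g\psi-\psi\|\leq C\delta$.

For $s=\sigma_\tau(W,e)\in S_{\rho R}$ and any $U_1\subset U$ we have
\[
\prod_{u\in U_1}\iota_u(s)=\prod_Z\sigma_\tau\big(j(Z)+U_1,\,k(Z,e)\big),
\]
where $Z$ runs over the classes of scale $\rho R$ contained in $W$. There are
at most $C$ factors on the right, and Proposition \ref{prop:cost} applies to
each with $r\leq C\rho$. In particular
$\iota_u(\Gamma_{\rho R})\subset\Gamma_R$. Since $s$ has order three, every
element of $\langle\iota_u(s):u\in U\rangle$ is a product of two elements of the
displayed form. Therefore
\[
d\big(\langle\iota_u(s):u\in U\rangle,\psi\big)\leq C\delta
\qquad(s\in S_{\rho R}).
\]
We have $\sharp S_{\rho R}\leq C$ and $\sharp U\geq c\rho^N$. So Lemma
\ref{lem:share} gives $\varphi$ and $u\in U$ with
\begin{equation}\label{eq:gain}
\|\varphi-\psi\|\leq C\delta,\qquad
d(\iota_u(S_{\rho R}),\varphi)\leq C\rho^{-\beta}\,d(S_R,\psi).
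\end{equation}

The element $u$ depends on $\psi$, so we move it to $0$. If $u=0$, let $f$ be
the identity. Otherwise choose $u'\in U\setminus\{0,u\}$. For each $i\in I$
choose $i',i''$ such that $i,i',i''$ are distinct, and put
\[
f_i=\sigma_{(i'',i,i')}(J+u',-u')\circ\sigma_{(i',i,i'')}(J+u',u-u').
\]
For $w\in J$, the two factors act by
$(w+u,i)\mapsto(w+u',i'')\mapsto(w,i)$. Both fix $(w+u,l)$ and $(w,l)$ for
$l\neq i$. So the product $f$ of all the $f_i$ maps $(w+u,i)$ to $(w,i)$ for
all $w\in J$ and $i\in I$. Thus $f\iota_u(s)f^{-1}=\iota(s)$ for all $s$. By
Proposition \ref{prop:cost}, $f\in\Gamma_R$ and $\|f\psi-\psi\|\leq C\delta$.

Hence \eqref{eq:gain} holds with $\psi'=f\varphi$ in place of $\varphi$ and
$\iota$ in place of $\iota_u$. It remains to fix $\rho$ so large that
$C\rho^{-\beta}\leq1/2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:T}]
Fix $R$ as in Lemma \ref{lem:embed}, and put $S=S_R$ and $R_n=\rho^nR$. By
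Proposition \ref{prop:ren} we may regard the groups as nested,
\[
G(\La)\supset\Gamma_{R_0}\supset\Gamma_{R_1}\supset\cdots.
\]
Let $g_n\in\Gamma_{R_n}$ be the element provided at scale $R_n$. Its support is
disjoint from that of every element of $\Gamma_{R_{n+1}}$. So the $g_n$ have
disjoint supports and generate a group $H\cong\bigoplus_{\N}\Z/3\Z$.

Given a unitary representation of $\Gamma_{R_0}=\langle S\rangle$ and a vector
$\psi$, put $\varepsilon=d(S,\psi)$ and $\psi_0=\psi$. Repeated use of
Proposition \ref{prop:ren} gives vectors $\psi_n$ with
\[
d(S_{R_n},\psi_n)\leq2^{-n}\varepsilon,\qquad
\|\psi_{n+1}-\psi_n\|+\|g_n\psi_n-\psi_n\|\leq C_*2^{-n}\varepsilon.
\]
They converge to a vector $\psi_\infty$, and
$\|\psi_\infty-\psi_n\|\leq2C_*2^{-n}\varepsilon$. Consequently
$\|g_n\psi_\infty-\psi_\infty\|\leq5C_*2^{-n}\varepsilon$. Every element of $H$
is a finite product of elements $g_n^{\pm1}$ with distinct indices. Thus
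$d(H,\psi_\infty)\leq10C_*\varepsilon$, and $d(H,\psi)\leq14C_*\varepsilon$.

Finally, if $d(H,\psi)<\|\psi\|$, the vector of least norm in the closed convex
hull of $H\psi$ is non-zero and fixed by $H$. This gives relative property (T).
\end{proof}

\section{Delone sets without flips}\label{sec:NF}

\begin{proof}[\bf Proof of Theorem \ref{thm:NF}]
We may assume $0\in\La$. By (LR), there are at most $Cr^N$ patches of radius
$r\geq1$. Let $\mathcal D(t)$ be the symmetric difference of $\La$ and $\La-t$.

(i) Let $R_0$ be the radius of the local rules and put $A=2R_0+2$. Suppose that
$\mathcal D(t)$ meets $B_R(p)$ but not $B_{AR}(p)\setminus B_R(p)$, where
$R\geq1$. The vectors $x$ for which $\La-x$ agrees with $\La$ on $B_{AR}(p)$ are
relatively dense. So there is $c'>0$ such that, for large $r$, the set
$B_r\setminus\{0\}$ contains at least $c'r^N$ disjoint balls $B_{AR}(p+x)$ with
such $x$. In each of them we either keep $\La$ or replace it by $\La-t+x$.

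A replacement changes only the inner ball $B_R(p+x)$, and a ball of radius
$R_0$ which meets the inner ball lies in $B_{AR}(p+x)$. Hence all resulting
sets are $R_0$-admissible, and so they belong to the hull. They show at least
$2^{c'r^N}$ different patches of radius $r$ at $0$. This is impossible for
large $r$.

(ii) Let $\La=\La_1\times\La_2$. Suppose, say, that
$(x_1,x_2)\in\La\setminus(\La-t)$ and $x_1\notin\La_1-t_1$. Then
$\{x_1\}\times\La_2\subset\mathcal D(t)$. In this way every point of
$\mathcal D(t)$ lies in a translate of $\{0\}\times\La_2$ or of
$\La_1\times\{0\}$ which is contained in $\mathcal D(t)$. If such a set meets
$B_R(p)$ with $R\geq1$, then it meets $B_{AR}(p)\setminus B_R(p)$, for a
constant $A$ depending only on the covering radii of $\La_1$ and $\La_2$.

(iii) By self-similarity, each of $\mathcal D(t)$ and
$\lambda\mathcal D(t/\lambda)$ lies in the $b_0$-neighborhood of the other.
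Iterating, we see that the same holds for $\lambda^{-n}\mathcal D(t)$ and
$\mathcal D(\lambda^{-n}t)$, with $b_0/(\lambda-1)$ in place of $b_0$. Put
$b_1=1+b_0/(\lambda-1)$.

Suppose that (NF) fails for a large $A$, at the radius $R$. Choose $n$ with
$R\leq\lambda^n<\lambda R$. We obtain $t'$ and $p'$ such that $\mathcal D(t')$
meets $B_{b_1}(p')$ but not $B_{A/\lambda-b_1}(p')\setminus B_{b_1}(p')$. Take
$x\in\La$ in this annulus with $|x-p'|\leq C$. Then $\La-x$ and $\La-t'-x$ both
contain $0$. If (NF) fails for every $A$, we let $A\to\infty$. Along a
subsequence both sets are eventually constant on every ball, as there are only
finitely many patches of each radius. Their limits are distinct elements of the
hull which agree outside a bounded set, contrary to the assumption.
\end{proof}

\begin{remark}
Both $N\geq3$ and (NF) enter through the exponent
$\beta=\gamma(\frac12-\frac1N)$. In the plane it vanishes, which is consistent
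with the amenability results of \cite{JMMS,OAI}, and our argument says nothing
about the Penrose tiling. Without (NF) we only have $\gamma=0$. Then
\eqref{eq:gain} bounds the error at the new scale by a constant multiple of the
old one, which is not enough to iterate. Linearly repetitive sets with flips,
such as cut and project sets of codimension one with an interval as window, are
therefore not covered by Theorem \ref{thm:T}.
\end{remark}

\end{document}
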